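\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\tr}{tr}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\newcommand{\E}{\mathcal E}

\begin{document}

\title[The mean volume of geodesic balls]{A sharp estimate for the mean volume of geodesic balls derived from a variation formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study geodesic balls in a closed Riemannian manifold, with no assumption on the curvature. We vary the determinant of the Jacobi operator of a geodesic segment by moving the ends of the segment, and obtain the sign of the averaged variation from convexity. It follows that, if the conjugate radius is at least $\pi$, then embedded balls of each radius $r\le\pi$ have, on average, at least the volume of a ball of radius $r$ in the unit sphere. Equality holds only in constant curvature $1$. In particular, the hemisphere conjecture on volumes of balls is true in the mean in every dimension. For manifolds without conjugate points we get a sharp comparison at every radius in terms of the Liouville entropy. Inequalities of Berger, Green, and Freire and Ma\~n\'e are limiting cases of one monotonicity statement.
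\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected $C^\infty$ Riemannian manifold of dimension $n\ge2$, and put $m=n-1$. We write $B(x,r)$ for the geodesic ball and $\inj M$ for the injectivity radius. The {\it conjugate radius} $c\in(0,\infty]$ is the infimum of the lengths of geodesic segments with conjugate ends. Always $\inj M\le c$. The {\it mean} of a function on $M$ is
$$
\av f=\frac1{\Vol M}\int_Mf(x)\,dx .
$$

For real $k$, let $\sn_k$ solve $y''+ky=0$ with $y(0)=0$ and $y'(0)=1$. Put $c_k=\pi/\sqrt k$ for $k>0$ and $c_k=\infty$ for $k\le0$. Let $\sigma_d$ be the volume of the unit $d$-sphere. In the simply connected space of constant curvature $k$, a sphere and a ball of radius $r\le c_k$ have the volumes
$$
\alpha_k(r)=\sigma_m\sn_k^m(r),\qquad V_k(r)=\int_0^r\alpha_k(t)\,dt .
$$

How small can a ball be if only the injectivity radius is known? The {\it hemisphere conjecture} grew out of the work of Berger \cite{B1} and is discussed in the survey \cite{CK}. It asserts that
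\begin{equation}
\Vol B(x,r)\ge\frac{\sigma_n}{2}\Big(\frac{2r}{\pi}\Big)^n\quad\text{for}\quad r\le\tfrac12\inj M .
\label{1.1}
\end{equation}
Pointwise estimates with smaller constants were proved by Croke \cite{C1,C4}. For the mean volume he proved \cite{C2}
\begin{equation}
\av{\Vol B(\cdot,r)}\ge\sigma_n\Big(\frac r\pi\Big)^n\quad\text{for}\quad r\le\inj M .
\label{1.2}
\end{equation}
This is sharp at $r=\inj M$, where it contains Berger's isoembolic inequality \cite{B2}. It falls short of \eqref{1.1} by the factor $2^{n-1}$. To our knowledge, it has remained open whether \eqref{1.1} holds in the mean, and what the best bound for the mean volume is when $r<\inj M$. We answer both questions.

Rescaling the metric, we may impose the {\it normalization condition}
\begin{equation}
c\ge\pi .
\label{1.3}
\end{equation}

\begin{theorem}\label{Th1.1}
Let $M$ satisfy \eqref{1.3}, and let $0<r\le\min(\pi,\inj M)$. Then
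\begin{equation}
\av{\Vol B(\cdot,r)}\ge\exp\av{\log\Vol B(\cdot,r)}\ge V_1(r).
\label{1.4}
\end{equation}
The second inequality is an equality for some such $r$ if and only if $M$ has constant sectional curvature $1$.
\end{theorem}

The case $r=\pi/2$ gives \eqref{1.1} in the mean (Corollary \ref{C3.1}), and the case $r=\pi$ is \eqref{1.2}. G\"unther's classical theorem gives the bound $V_1(r)$ when the sectional curvature is at most $1$. Thus, for mean volumes, his hypothesis can be replaced with its much weaker consequence \eqref{1.3}.

The closest earlier tool is the Berger--Kazdan inequality \cite{K}, \cite[Appendices D, E]{Be}. It treats the radii $r$ and $\pi-r$ together. It therefore gives a sharp bound for the mean area of spheres at the single radius $\pi/2$, and for the integral of this area over $(0,\pi)$. Theorem \ref{Th1.1} needs a sharp bound at each radius separately.

\bigskip

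We turn to an analytic form of the problem. Let $SM$ be the unit tangent bundle, $\varphi^t$ the geodesic flow, and $\mu$ the Liouville measure of total mass $1$. Let $j(v,r)$ be the volume density in geodesic polar coordinates, in the direction $v\in SM$ and at the distance $r$. It is positive for $0<r<c$. Our main object is its geometric mean
\begin{equation}
u(r)=\exp\Big(\frac1m\int_{SM}\log j(v,r)\,d\mu(v)\Big),\qquad0<r<c .
\label{1.5}
\end{equation}
In constant curvature $k$ we have $u=\sn_k$. Put
$$
k_0=\frac{\av{\operatorname{Scal}}}{n(n-1)},\qquad
k_1=\begin{cases}\pi^2/c^2&\text{if }c<\infty,\\ -(h/m)^2&\text{if }c=\infty,\end{cases}
$$
where $h$ is the metric entropy of the geodesic flow with respect to $\mu$.

\begin{theorem}\label{Th1.2}
For every closed manifold $M$ we have $k_0\le k_1$ and
\begin{equation}
\sn_{k_1}(r)\le u(r)\le\sn_{k_0}(r)\quad\text{for}\quad0<r<c .
\label{1.6}
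\end{equation}
If $M$ has constant sectional curvature $k$, then $k_0=k_1=k$. Otherwise all three inequalities are strict.
\end{theorem}

The inequality $k_0\le k_1$ is known. For $c<\infty$ it is due to Berger and Green \cite{G2}. For $c=\infty$ it is due to Freire and Ma\~n\'e \cite{FM}, and contains the theorem of Hopf and Green \cite{H,G1}. The essential new statement is the lower bound in \eqref{1.6}.

Our method has a parallel in the work of Jollivet and Sharafutdinov \cite{JS} on the Steklov zeta function. To compare a planar domain with the disk, they deform it and write the variation of the zeta function as a trace built from the Dirichlet-to-Neumann operator. Jensen's inequality gives the sign of the trace, and the estimate is read off at the end of the deformation. We work with the Jacobi operator of a geodesic segment. Its determinant is the analog of the zeta function, and our deformation moves the ends of the segment. Section 5 shows that, for a scalar periodic Jacobi equation, \eqref{1.5} is expressed through the very operator studied in \cite{JS}.

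For fixed $r>0$, the function $k\mapsto\sn_k(r)$ is a strictly decreasing bijection of $(-\infty,\pi^2/r^2)$ onto $(0,\infty)$. Hence the conditions
\begin{equation}
u(r)=\sn_{K(r)}(r),\qquad K(r)<\pi^2/r^2
\label{1.7}
\end{equation}
define a function $K$ on $(0,c)$. We call $K(r)$ the {\it effective curvature at the scale} $r$. This is the quantity that is monotone along the deformation.

\begin{theorem}\label{Th1.3}
For every closed manifold $M$,

{\rm(1)} the function $K$ is non-decreasing on $(0,c)$;

{\rm(2)} $K(r)\to k_0$ as $r\to0$;

{\rm(3)} $\lim_{r\to c}K(r)\le k_1$, with equality when $c=\infty$.

If $K$ takes the same value at two different points, then $M$ has constant sectional curvature.
\end{theorem}

Section 2 contains the variation formula. In Section 3 we derive Theorems \ref{Th1.1} and \ref{Th1.2} from Theorem \ref{Th1.3} and give three applications. Theorem \ref{Th1.3} is proved in Section 4.

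\section{The Jacobi determinant and its variation with respect to the ends of a segment}

\subsection{Jacobi tensors}
Fix $v\in SM$, and choose a parallel orthonormal frame of the normal bundle of the geodesic $\gamma_v$. In this frame the Jacobi equation reads
\begin{equation}
Y''(t)+R_v(t)Y(t)=0,
\label{2.1}
\end{equation}
where $R_v(t)$ is a symmetric $m\times m$ matrix. Let $A_v(s,t)$ and $C_v(s,t)$ be the matrix solutions of \eqref{2.1}, in the variable $t$, with the initial data
$$
A_v=0,\quad\partial_tA_v=I,\quad C_v=I,\quad\partial_tC_v=0\qquad\text{at }t=s .
$$
The matrix $A_v(s,t)$ is invertible for $0<t-s<c$, and
\begin{equation}
\det A_v(s,t)=j(\varphi^sv,t-s).
\label{2.2}
\end{equation}
By Taylor's formula, uniformly in $v$,
\begin{equation}
A_v(0,r)=rI-\frac{r^3}6R_v(0)+O(r^4)\quad\text{as }r\to0 .
\label{2.3}
\end{equation}
Since $\tr R_v(0)=\operatorname{Ric}(v,v)$ has the $\mu$-average $mk_0$, this gives
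\begin{equation}
\log u(r)=\log r-\frac{k_0}6r^2+O(r^3).
\label{2.4}
\end{equation}

\subsection{The variation formula}
We use the norm $\|T\|^2=\tr(TT^{\top})$. The next identity is a differentiated form of the classical reduction of order for \eqref{2.1}. Its useful feature is that the curvature does not appear in it.

\begin{lemma}\label{L2.1}
For $0<t-s<c$,
\begin{equation}
\frac{\partial^2}{\partial t\,\partial s}\log\det A_v(s,t)=\big\|A_v(s,t)^{-1}\big\|^2 .
\label{2.5}
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $v$ and denote $\partial_t$ by a prime. The matrix $\partial_sA$ solves \eqref{2.1}. Differentiate the identities $A(s,s)=0$ and $A'(s,s)=I$ in $s$. At $t=s$ this gives $\partial_sA=-I$ and $(\partial_sA)'=-A''=RA=0$. Hence $\partial_sA=-C$, and
\begin{equation}
\partial_s\log\det A=-\tr(A^{-1}C).
\label{2.6}
\end{equation}
Since $R$ is symmetric, Wronskians of solutions do not depend on $t$. Evaluating them at $t=s$, we find
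$$
(A')^{\top}A=A^{\top}A',\qquad(A')^{\top}C-A^{\top}C'=I .
$$
The first identity says that $A'A^{-1}=(A^{\top})^{-1}(A')^{\top}$. Therefore
$$
(A^{-1}C)'=A^{-1}\big(C'-A'A^{-1}C\big)
=A^{-1}(A^{\top})^{-1}\big(A^{\top}C'-(A')^{\top}C\big)=-A^{-1}(A^{\top})^{-1}.
$$
It remains to differentiate \eqref{2.6} in $t$.
\end{proof}

{\bf Remark.} By the Gelfand--Yaglom formula, $2^m\det A_v(s,t)=e^{-\zeta'(0)}$, where $\zeta$ is the zeta function of the operator $-d^2/dt^2-R_v$ on $[s,t]$ with Dirichlet conditions. The matrix $-A_v(s,t)^{-1}$ is an off-diagonal block of the Dirichlet-to-Neumann map of that operator. So \eqref{2.5} expresses a variation of $\zeta'(0)$ through the Dirichlet-to-Neumann map. This interpretation is not needed in the proofs.

\subsection{Averaging and convexity}
For $0<r<c$, set
$$
\E(r)=\frac1m\int_{SM}\big\|A_v(0,r)^{-1}\big\|^2\,d\mu(v)-\frac1{u(r)^2}.
$$

\begin{lemma}\label{L2.2}
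The function $u$ is smooth on $(0,c)$, and
\begin{equation}
(\log u)''=-u^{-2}-\E,\qquad\E\ge0 .
\label{2.7}
\end{equation}
If $\E(r)=0$, then $A_v(0,r)^{\top}A_v(0,r)=u(r)^2I$ for all $v\in SM$.
\end{lemma}

\begin{proof}
The function $\log j$ is smooth on $SM\times(0,c)$, and $SM$ is compact. So we may differentiate under the integral sign. By \eqref{2.2} and the invariance of $\mu$ under the geodesic flow,
$$
\int_{SM}\log\det A_v(s,t)\,d\mu(v)=m\log u(t-s).
$$
Apply $\partial_t\partial_s$, use \eqref{2.5}, and set $s=0$, $t=r$. This gives
\begin{equation}
-(\log u)''(r)=\frac1m\int_{SM}\big\|A_v(0,r)^{-1}\big\|^2\,d\mu(v),
\label{2.8}
\end{equation}
which is the equation in \eqref{2.7}.

The sign comes from two applications of convexity. The inequality of arithmetic and geometric means, applied to the squared singular values of $A_v(0,r)^{-1}$, gives
$$
\frac1m\big\|A_v(0,r)^{-1}\big\|^2\ge j(v,r)^{-2/m}.
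$$
Jensen's inequality for the exponential function gives
$$
\int_{SM}j(v,r)^{-2/m}\,d\mu\ge\exp\Big(-\frac2m\int_{SM}\log j(v,r)\,d\mu\Big)=u(r)^{-2}.
$$
Hence $\E(r)\ge0$.

Suppose that $\E(r)=0$. The integrands are continuous and $\mu$ has full support. So the first inequality is an equality for every $v$, and all singular values of $A_v(0,r)$ equal $j(v,r)^{1/m}$. Equality in the second one means that $j(v,r)=u(r)^m$ for every $v$.
\end{proof}

\section{Proof of Theorems \ref{Th1.1} and \ref{Th1.2}}

Throughout this section we take Theorem \ref{Th1.3} for granted.

\subsection{Proof of Theorem \ref{Th1.2}}
Let $0<r<c$. By Theorem \ref{Th1.3},
$$
k_0\le K(r)\le k_1<\pi^2/r^2 .
$$
Since $\sn_k(r)$ decreases strictly in $k$ on this range, \eqref{1.6} follows from \eqref{1.7}. If the curvature is not constant, then $K$ is strictly increasing. So $k_0<K(r)<k_1$, and all the inequalities are strict.

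If the curvature equals a constant $k$, then $K\equiv k=k_0$ and $c=c_k$. For $k>0$ we get $k_1=k$ from the definition of $k_1$. For $k\le0$ we get it from statement (3) of Theorem \ref{Th1.3}. \hfill$\Box$

\subsection{Proof of Theorem \ref{Th1.1}}
For $x\in M$, put
$$
\alpha(x,t)=\int_{S_xM}j(v,t)\,dv,\qquad V(x,r)=\int_0^r\alpha(x,t)\,dt ,
$$
where $dv$ is the standard measure on the unit sphere $S_xM$. Then $V(x,r)=\Vol B(x,r)$ for $r\le\inj M$.

\begin{lemma}\label{L3.1}
Let $k\ge k_1$. Then
\begin{align}
\av{\log\alpha(\cdot,t)}&\ge\log\alpha_k(t)&&\text{for }0<t<c_k,\label{3.1}\\
\av{\log V(\cdot,r)}&\ge\log V_k(r)&&\text{for finite }r\text{ with }0<r\le c_k .\label{3.2}
\end{align}
Equality at one value of $t$ or $r$ holds if and only if $M$ has constant sectional curvature $k$.
\end{lemma}

\begin{proof}
The condition $k\ge k_1$ implies $c_k\le c$. By Theorem \ref{Th1.2}, the function $w=\log(u/\sn_k)$ is non-negative on $(0,c_k)$. It is strictly positive there unless $M$ has constant curvature $k$.

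Apply Jensen's inequality on $S_xM$ and average over $x$. This gives
\begin{equation}
\av{\log\alpha(\cdot,t)}\ge\log\sigma_m+m\log u(t)=\log\alpha_k(t)+m\,w(t),
\label{3.3}
\end{equation}
and \eqref{3.1} follows.

Let $0<\rho<r$. Jensen's inequality for the probability measure $\alpha_k(t)\,dt/V_k(\rho)$ on $(0,\rho)$ gives
$$
\log\frac{V(x,\rho)}{V_k(\rho)}\ge\frac1{V_k(\rho)}\int_0^\rho\log\frac{\alpha(x,t)}{\alpha_k(t)}\,\alpha_k(t)\,dt .
$$
The integrand is bounded, since $\alpha/\alpha_k\to1$ uniformly as $t\to0$. Average over $x$, and use \eqref{3.3} and $V(x,r)\ge V(x,\rho)$. Letting $\rho\to r$, we obtain
$$
\av{\log V(\cdot,r)}\ge\log V_k(r)+\frac m{V_k(r)}\int_0^rw(t)\,\alpha_k(t)\,dt .
$$
This proves \eqref{3.2}. Both inequalities are strict if $w>0$. In constant curvature $k$ both are equalities.
\end{proof}

Condition \eqref{1.3} implies $k_1\le1$. Lemma \ref{L3.1} with $k=1$ therefore gives the second inequality in \eqref{1.4} and its equality case. The first one is Jensen's inequality. \hfill$\Box$

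\subsection{Applications}
We begin with the hemisphere conjecture in the mean.

\begin{corollary}\label{C3.1}
For every closed manifold $M$ and every $0<r\le\frac12\inj M$,
$$
\av{\Vol B(\cdot,r)}\ge\frac{\sigma_n}2\Big(\frac{2r}\pi\Big)^n .
$$
Equality holds if and only if $M$ is a round sphere of diameter $2r$.
\end{corollary}

\begin{proof}
Rescale the metric so that $r=\pi/2$. Then $c\ge\inj M\ge\pi$, and Theorem \ref{Th1.1} gives the inequality because $V_1(\pi/2)=\sigma_n/2$. In the case of equality, $M$ is a quotient of the unit sphere. Since $\inj M\ge\pi$, its volume is at least $\sigma_n$, so the quotient is trivial. The converse is clear.
\end{proof}

For manifolds without conjugate points, Croke \cite{C3} proved that balls in the universal cover are at least as large as Euclidean balls in the limit $r\to\infty$. The next statement holds at every radius and takes the entropy into account.

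\begin{corollary}\label{C3.2}
Let $M$ have no conjugate points, and put $k_1=-(h/m)^2$. Let $\widetilde B(x,r)$ be the ball in the universal cover centered at a lift of $x$. For every $r>0$,
$$
\av{\Vol\widetilde B(\cdot,r)}\ge V_{k_1}(r)\ge V_0(r).
$$
The first inequality is an equality for some $r$ if and only if $M$ has constant sectional curvature.
\end{corollary}

\begin{proof}
The exponential maps of the universal cover are diffeomorphisms, so $\Vol\widetilde B(x,r)=V(x,r)$ for all $r$. Apply Lemma \ref{L3.1} with $k=k_1$ and Jensen's inequality.
\end{proof}

Control at each radius also yields a sharp bound for the first positive eigenvalue $\lambda_1$ of the Laplacian. Non-sharp bounds of this type go back to Berger and Croke, see \cite{C1}.

\begin{corollary}\label{C3.3}
Let $\inj M\ge\pi$, and put $\nu=\Vol M/\sigma_n$. Then
$$
\lambda_1(M)\le\nu\big((n+1)\nu-1\big),
$$
with equality if and only if $M$ is the unit sphere.
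\end{corollary}

\begin{proof}
Use the test function $f(y)=\cos\min\big(d(x,y),\pi\big)$. Its variance is a double integral over $M\times M$. Keeping only the part over $B(x,\pi)\times B(x,\pi)$, we get
$$
\frac{\lambda_1}{2\Vol M}\int_0^\pi\!\!\int_0^\pi(\cos t-\cos t')^2\alpha(x,t)\,\alpha(x,t')\,dt\,dt'
\le\int_0^\pi\sin^2t\;\alpha(x,t)\,dt .
$$
Average this over $x$. By \eqref{3.1} and Jensen's inequality,
$$
\av{\alpha(\cdot,t)\,\alpha(\cdot,t')}\ge\alpha_1(t)\,\alpha_1(t'),\qquad\av{\alpha(\cdot,t)}\ge\alpha_1(t).
$$
We have $\int_0^\pi\cos t\;\alpha_1\,dt=0$ and $\int_0^\pi\cos^2t\;\alpha_1\,dt=\sigma_n/(n+1)$. So the mean of the left-hand side is at least $\lambda_1\sigma_n/((n+1)\nu)$. The mean of the right-hand side is
$$
\int_0^\pi\av{\alpha}\,dt-\int_0^\pi\cos^2t\;\av{\alpha}\,dt\le\Vol M-\frac{\sigma_n}{n+1}.
$$
This proves the inequality. Equality forces $\av{\alpha}=\alpha_1$, and hence constant curvature $1$ by Lemma \ref{L3.1}. Then $M$ is the unit sphere, as in Corollary \ref{C3.1}. For the unit sphere, both sides equal $n$.
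\end{proof}

\section{Proof of Theorem \ref{Th1.3}}

\subsection{A comparison lemma}
For real $k$, consider the function
$$
w_k=\log(u/\sn_k)\quad\text{on}\quad I_k=\big(0,\min(c,c_k)\big).
$$
Since $(\log\sn_k)''=-\sn_k^{-2}$, formulas \eqref{2.7} and \eqref{2.4} give
\begin{equation}
w_k''=\frac{1-e^{-2w_k}}{\sn_k^2}-\E,\qquad\E\ge0,
\label{4.1}
\end{equation}
\begin{equation}
w_k(r)=\frac{k-k_0}6\,r^2+O(r^3)\quad\text{as }r\to0 .
\label{4.2}
\end{equation}
For $r\in I_k$, definition \eqref{1.7} shows that
\begin{equation}
w_k(r)\text{ and }k-K(r)\text{ have the same sign, and vanish together.}
\label{4.3}
\end{equation}
The following argument is a one-dimensional version of Ahlfors' proof of the Schwarz lemma \cite{A}.

\begin{lemma}\label{L4.1}
If $w_k(r_1)<0$ for some $r_1\in I_k$, then $c_k\ge c$ and $w_k<0$ on $[r_1,c)$.
\end{lemma}

\begin{proof}
Let $(p,q)$ be the component of $\{r\in I_k\mid w_k(r)<0\}$ that contains $r_1$. Then $w_k(r)\to0$ as $r\to p$. This follows from continuity if $p>0$, and from \eqref{4.2} if $p=0$.

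By \eqref{4.1}, the function $w_k$ is concave on $(p,q)$. It starts from $0$ and is negative at $r_1$. Hence
\begin{equation}
w_k(r)\le w_k(r_1)<0\quad\text{for}\quad r_1\le r<q .
\label{4.4}
\end{equation}
So $q$ cannot be an interior point of $I_k$, and $q=\min(c,c_k)$.

If $c_k<c$, then $u(c_k)>0$ and $\sn_k(c_k)=0$. Then $w_k(r)\to+\infty$ as $r\to c_k$, contrary to \eqref{4.4}. Thus $q=c\le c_k$.
\end{proof}

\subsection{Monotonicity}
Let $0<r_1<r_2<c$, and take any $k<K(r_1)$. Then $k<\pi^2/r_1^2$, so $r_1\in I_k$. By \eqref{4.3}, $w_k(r_1)<0$. Lemma \ref{L4.1} gives $r_2\in I_k$ and $w_k(r_2)<0$, that is, $k<K(r_2)$. Letting $k\to K(r_1)$, we get $K(r_1)\le K(r_2)$. This proves statement (1).

\subsection{The two ends of the deformation}
By \eqref{4.2} and \eqref{4.3}, for each $k\ne k_0$ the difference $k-K(r)$ has the sign of $k-k_0$ when $r$ is small. This proves statement (2).

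If $c<\infty$, statement (3) follows at once from $K(r)<\pi^2/r^2$.

Let $c=\infty$. The same inequality shows that $K(r)$ increases to a limit $-\eta^2$ with $\eta\ge0$. Thus $u\ge\sn_{-\eta^2}$ everywhere. For each $\eta'>\eta$ we also have $u(r)\le\sn_{-\eta'^2}(r)$ when $r$ is large. Consequently
\begin{equation}
\lim_{r\to\infty}\frac{\log u(r)}r=\eta .
\label{4.5}
\end{equation}

To identify $\eta$, put
$$
U_r(v)=\partial_tA_v(-r,t)\,A_v(-r,t)^{-1}\big|_{t=0}.
$$
We use two known facts about closed manifolds without conjugate points. The limit $U(v)=\lim_{r\to\infty}U_r(v)$ exists for every $v$ and is bounded \cite{G1}. Moreover, $h=\int_{SM}\tr U\,d\mu$ \cite{FM}.

Since $\tr U_r(v)=\partial_t\log\det A_v(-r,t)|_{t=0}$, the function $\tr U_r(v)$ decreases in $r$ by \eqref{2.5}. By \eqref{2.2} and the invariance of $\mu$, its integral over $SM$ equals $m(\log u)'(r)$. Monotone convergence gives $(\log u)'(r)\to h/m$. Comparing this with \eqref{4.5}, we obtain $\eta=h/m$. Statement (3) is proved.

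\subsection{The case of equality}
Suppose that $K(r_1)=K(r_2)=k$ with $r_1<r_2$. Then $(0,r_2]\subset I_k$. By statement (1) and \eqref{4.3}, the function $w=w_k$ is non-negative on $(0,r_1]$ and vanishes on $[r_1,r_2]$. In particular, $w(r_1)=w'(r_1)=0$.

Fix $0<\varepsilon<r_1$. Since $1-e^{-2w}\le2w$, equation \eqref{4.1} gives $w''\le Lw$ on $[\varepsilon,r_1]$ with some constant $L$. By Taylor's formula,
$$
0\le w(r)=\int_r^{r_1}(t-r)\,w''(t)\,dt\le Lr_1\int_r^{r_1}w(t)\,dt,\qquad\varepsilon\le r\le r_1 .
$$
Gronwall's lemma yields $w=0$ on $[\varepsilon,r_1]$. Since $\varepsilon$ is arbitrary, $w=0$ on $(0,r_1]$.

Now \eqref{4.1} shows that $\E=0$ on $(0,r_1]$. By Lemma \ref{L2.2},
$$
A_v(0,r)^{\top}A_v(0,r)=\sn_k^2(r)\,I\quad\text{for all }v\in SM\text{ and }0<r\le r_1 .
$$
By \eqref{2.3}, the left-hand side is $r^2I-\frac13r^4R_v(0)+O(r^5)$. The right-hand side is $r^2I-\frac13kr^4I+O(r^6)$. Hence $R_v(0)=kI$ for every $v$, and all sectional curvatures equal $k$. \hfill$\Box$

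\section{The periodic case and the Steklov operator}

This section is not used above. It makes the connection with \cite{JS} precise.

Let $a$ be a smooth positive function on the unit circle with $\int_0^{2\pi}a^{-1}\,d\theta=2\pi$. Let $\Lambda e^{il\theta}=|l|e^{il\theta}$ and $\Lambda_a=a^{1/2}\Lambda a^{1/2}$. The zeta function $\zeta_a$ of $\Lambda_a$ is the Steklov zeta function of \cite{JS}.

Define $f$ by $f'=a(2f)$ and $f(0)=0$. Then $f(t+\pi)=f(t)+\pi$. The functions $(f')^{-1/2}\cos f$ and $(f')^{-1/2}\sin f$ have Wronskian $1$. They solve a scalar equation \eqref{2.1} with a $\pi$-periodic coefficient $R$, for which
$$
A(s,t)=\frac{\sin\big(f(t)-f(s)\big)}{\sqrt{f'(s)f'(t)}} .
$$
Here conjugate points lie exactly at the distance $\pi$. The analog of \eqref{1.5} is
$$
\log u(r)=\frac1\pi\int_0^\pi\log A(s,s+r)\,ds .
$$
With $\theta=2f(t)$, put
$$
\phi_l=(2\pi a)^{-1/2}e^{2ilt},\qquad\varepsilon_l=(\Lambda_a\phi_l,\phi_l)_{L^2}-l\qquad(l\ge1).
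$$
The inequalities $\varepsilon_l\ge0$ are proved in \cite[Lemma 2.1]{JS2}. They are the input of the convexity argument in \cite[Section 5]{JS}.

\begin{proposition}\label{P5.1}
For $0<r<\pi$,
\begin{equation}
\log\frac{u(r)}{\sin r}=2\sum_{l=1}^\infty\varepsilon_l\,\frac{\sin^2lr}{l^2}.
\label{5.1}
\end{equation}
\end{proposition}

\begin{proof}
The quotient $A(s,s+r)/\sin r$ extends to a smooth positive function that is $\pi$-periodic in both variables and equals $1$ at $r=0$. Also $A(s,t)=-A(t,s)$. So $w=\log(u/\sin)$ extends to a smooth, even, $\pi$-periodic function with $w(0)=0$.

We use Douglas' formula
$$
(\Lambda g,g)_{L^2}=\frac1{8\pi}\int_0^{2\pi}\!\!\int_0^{2\pi}\frac{|g(\theta)-g(\theta')|^2}{\sin^2\frac{\theta-\theta'}2}\,d\theta\,d\theta'
$$
with $g=a^{1/2}\phi_l$. Substitute $\theta=2f(t)$ and $\theta'=2f(s)$. The proof of \eqref{2.8} applies to the average over $s$, and we obtain
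$$
l+\varepsilon_l=\frac1{\pi^2}\int_0^\pi\!\!\int_0^\pi\frac{\sin^2l(t-s)}{A(s,t)^2}\,ds\,dt
=-\frac1\pi\int_0^\pi\sin^2lr\;(\log u)''(r)\,dr .
$$
Subtract the same identity for $a\equiv1$ and integrate by parts twice:
$$
\varepsilon_l=-\frac{2l^2}\pi\int_0^\pi w(r)\cos2lr\,dr .
$$
Thus $-\varepsilon_l/l^2$ is the Fourier coefficient of $w$ at $\cos2lr$. Together with $w(0)=0$, this gives \eqref{5.1}.
\end{proof}

So, in the periodic scalar case, the bound $u(r)\ge\sin r$ follows from the Steklov inequalities $\varepsilon_l\ge0$. We can also compare the coefficients of $r^2$ in \eqref{5.1}. The trace formula of \cite[Section 3.4]{JS} gives $2\sum_l\varepsilon_l=\zeta_a(-1)-2\zeta_R(-1)$, where $\zeta_R$ is the Riemann zeta function. Hence
$$
1-\frac1\pi\int_0^\pi R(t)\,dt=6\big(\zeta_a(-1)-2\zeta_R(-1)\big).
$$
The periodic case of the inequality $k_0\le k_1$ is therefore the value $s=-1$ of the inequality $\zeta_a(s)\ge2\zeta_R(s)$ of \cite{JS}.

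Formula \eqref{5.1} also implies $\frac1\pi\int_0^\pi A(s,s+r)\,ds\ge\sin r$. This is the centroaffine inequality conjectured by Tabachnikov \cite{T}. It can be extracted from Kazdan's inequality \cite{K} as well, because periodicity identifies the radii $r$ and $\pi-r$. We claim no novelty for that special case.

\section{Concluding remarks}

For a general geodesic there is neither periodicity nor a Fourier expansion, and the Jacobi equation is a system. What this case shares with the Steklov setting is the kernel $A^{-2}$, in the form \eqref{2.5}, together with the use of convexity.

The proofs of statements (1) and (2) of Theorem \ref{Th1.3} use only the invariance of $\mu$. They hold for every probability measure on $SM$ invariant under the geodesic flow, with $k_0=\frac1m\int\operatorname{Ric}(v,v)\,d\mu$. For $c=\infty$, Theorem \ref{Th1.3} also refines the entropy estimate of \cite{FM}. The numbers $m\sqrt{-K(r)}$ decrease from the bound $m\sqrt{-k_0}$ of that paper to the exact value $h$.

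We have not proved the pointwise conjecture \eqref{1.1}. Corollary \ref{C3.1} gives it for at least one center in every closed manifold. It gives it for all centers when the volume of a ball does not depend on its center, for instance in homogeneous manifolds. Averaging is essential in Lemma \ref{L2.2}, where it turns the mixed derivative in \eqref{2.5} into a second derivative in the radius. We do not know how to replace this step at a fixed center.

\begin{thebibliography}{99}

\bibitem{A} L.~V. Ahlfors, An extension of Schwarz's lemma, {\it Trans. Amer. Math. Soc.} {\bf43} (1938), 359--364.

\bibitem{B1} M. Berger, Some relations between volume, injectivity radius, and convexity radius in Riemannian manifolds, in: {\it Differential Geometry and Relativity}, Reidel, 1976, 33--42.

\bibitem{B2} M. Berger, Une borne inf\'erieure pour le volume d'une vari\'et\'e riemannienne en fonction du rayon d'injectivit\'e, {\it Ann. Inst. Fourier} {\bf30} (1980), 259--265.

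\bibitem{Be} A.~L. Besse, {\it Manifolds all of whose Geodesics are Closed}, Springer, 1978.

\bibitem{C1} C.~B. Croke, Some isoperimetric inequalities and eigenvalue estimates, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf13} (1980), 419--435.

\bibitem{C2} C.~B. Croke, Curvature free volume estimates, {\it Invent. Math.} {\bf76} (1984), 515--521.

\bibitem{C3} C.~B. Croke, Volumes of balls in manifolds without conjugate points, {\it Internat. J. Math.} {\bf3} (1992), 455--467.

\bibitem{C4} C.~B. Croke, Area of small disks, {\it Bull. London Math. Soc.} {\bf41} (2009), 701--708.

\bibitem{CK} C.~B. Croke and M. Katz, Universal volume bounds in Riemannian manifolds, {\it Surveys in Differential Geometry} {\bf8} (2003), 109--137.

\bibitem{FM} A. Freire and R. Ma\~n\'e, On the entropy of the geodesic flow in manifolds without conjugate points, {\it Invent. Math.} {\bf69} (1982), 375--392.

\bibitem{G1} L.~W. Green, A theorem of E.~Hopf, {\it Michigan Math. J.} {\bf5} (1958), 31--34.

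\bibitem{G2} L.~W. Green, Auf Wiedersehensfl\"achen, {\it Ann. of Math.} {\bf78} (1963), 289--299.

\bibitem{H} E. Hopf, Closed surfaces without conjugate points, {\it Proc. Nat. Acad. Sci. USA} {\bf34} (1948), 47--51.

\bibitem{JS} A. Jollivet and V. Sharafutdinov, An estimate for the Steklov zeta function of a planar domain derived from a first variation formula, arXiv preprint, 2020.

\bibitem{JS2} A. Jollivet and V. Sharafutdinov, An inequality for the Steklov spectral zeta function of a planar domain, {\it J. Spectr. Theory} {\bf8} (2018), 271--296.

\bibitem{K} J.~L. Kazdan, An isoperimetric inequality and Wiedersehen manifolds, in: {\it Seminar on Differential Geometry}, Ann. of Math. Studies {\bf102}, Princeton, 1982, 143--157.

\bibitem{T} S. Tabachnikov, Variations on R.~Schwartz's inequality for the Schwarzian, {\it Discrete Comput. Geom.} {\bf46} (2011), 724--742.

\end{thebibliography}

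\end{document}
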